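\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\overline{d}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}\ }
\newcommand{\done}{\hfill$\Diamond$\medskip}

\begin{document}
\title[Cosmetic Surgeries and Cosmetic Crossings]{Heegaard Floer Homology, Cosmetic Surgeries and Cosmetic Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{Gai} Gainullin uses Heegaard Floer homology to show that a {\em null-homologous} knot in an L-space is determined by its oriented exterior, extending the theorem of Gordon and Luecke for $S^3$, \cite{GL}. He also treats knots in lens spaces of square-free order. In \cite{LM} Lidman and Moore apply his theorem to crossing changes. They prove the cosmetic crossing conjecture for a knot whose branched double cover is an L-space, provided the first homology of the cover is a sum of cyclic groups of square-free order. The proviso is there to make a certain knot in the cover null-homologous. Boninger has since proved the conjecture for special alternating knots, \cite{Bon1}, and under a condition on the Alexander polynomial, \cite{Bon2}. Further cases of both problems are due to Ito, \cite{Ito}, and of the first to Ichihara and Saito, \cite{IS}. To our knowledge, the cosmetic crossing conjecture has remained open for alternating knots, and the oriented knot complement problem for lens spaces.

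In this paper we remove the homological hypotheses and settle both problems, as consequences of the cosmetic surgery conjecture for L-spaces. Throughout, $M$ is a compact, connected, oriented three-manifold whose boundary is a torus, and $M(\al)$ is its filling along the slope $\al$.

\begin{defn}
Two distinct slopes $\al$, $\be$ are {\em purely cosmetic} if there is an orientation-preserving homeomorphism $M(\al)\to M(\be)$.
\end{defn}

\noindent The cosmetic surgery conjecture, \cite[Problem 1.81(A)]{Kir}, predicts that when $M$ is irreducible and not a solid torus, such slopes must be related by a homeomorphism of $M$. If $b_1(M)=1$, there is a unique slope $\la$ of finite order in $H_1(M;\Z)$. We call this order $g$. Our first result needs no assumption on Floer homology.

\begin{thm}\label{thm:general}
Suppose $b_1(M)=1$ and $M$ has a purely cosmetic pair of slopes. Then $g=1$, so that $M$ is the exterior of a null-homologous knot in a rational homology sphere, and the symmetrized Alexander polynomial satisfies $\Delta_M''(1)=0$.
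\end{thm}

\noindent For knots in integer homology spheres, where $g=1$ automatically, this is due to Boyer and Lines, \cite{BL}. When the fillings are L-spaces we can finish the argument.

\begin{thm}\label{thm:Lspace}
Suppose $\partial M$ is incompressible and at least two fillings of $M$ are L-spaces. Then $M$ has no purely cosmetic pair of slopes. In particular, an L-space arises at most once, as an oriented manifold, among the fillings of any $M$ with incompressible boundary.
\end{thm}

\noindent For exteriors of knots in L-space homology spheres, the last statement was proved by Wu, \cite{Wu}. Say that $K\subset Y$ is {\em determined by its oriented exterior} if every knot in $Y$ with the same oriented exterior is the image of $K$ under an orientation-preserving homeomorphism of $Y$, cf.\ \cite[Problem 1.81(D)]{Kir}.

\begin{cor}\label{cor:compl}
A knot $K$ in a rational homology sphere $Y$ is determined by its oriented exterior in each of the following cases:
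\begin{enumerate}
\item $Y$ is an L-space, for example a lens space, and the exterior of $K$ has incompressible boundary;
\item the order of $[K]$ in $H_1(Y;\Z)$ differs from the order of its self-linking number in $\Q/\Z$.
\end{enumerate}
\end{cor}

\noindent The knots left out of (1) are the unknot and the cores of Heegaard solid tori in lens space summands. Some exception is necessary, as the two cores of $L(p,q)$ show when $q^2\not\equiv 1 \bmod p$.

\begin{defn}
A {\em crossing circle} for a knot $K\subset S^3$ is the boundary $C$ of a disc meeting $K$ transversely in two points of opposite sign. A {\em generalized crossing change} is $1/n$ surgery on $C$, with $n\neq 0$. It is {\em nugatory} if $C$ bounds a disc in $S^3-K$.
\end{defn}

\noindent Ordinary crossing changes have $n=\pm1$. The cosmetic crossing conjecture, \cite[Problem 1.58]{Kir}, asserts that a crossing change which preserves the knot type is nugatory. Let $\Sigma(K)$ be the branched double cover.

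\begin{cor}\label{cor:cross}
Suppose a generalized crossing change along $C$ turns $K$ into a knot isotopic to $K$. Then the lifts of $C$ are null-homologous in $\Sigma(K)$. If $\Sigma(K)$ is an L-space, the change is nugatory. In particular, every alternating or quasi-alternating knot satisfies the cosmetic crossing conjecture.
\end{cor}

Roberts, \cite{Rob}, extends knot Floer homology to knots and based links in arbitrary homology classes. There an Alexander index is defined on a three-manifold only modulo a lattice, indices are compared across a surgery cobordism by lifting them, and the Euler characteristic is a torsion. We need no theorem from \cite{Rob}, but a similar indexing appears here. On the trace of a surgery the $Spin^c$ structures carry a rational index, which survives on each end only modulo an integer. We choose the lifts at random, so as to be uniformly distributed on both ends at once. Let $\dd(Y)$ be the mean of the correction terms of $Y$, and let $s(q,p)$ be the Dedekind sum. With the conventions of section \ref{sec:fill} we obtain:

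\begin{thm}\label{thm:mono}
If $b_1(M)=1$, then
$$
\dd\big(M(p\mu+q\la)\big)-s(q,p)+\frac16\Big(1-\frac1{g^2}\Big)\frac qp
$$
is a non-increasing function of $q/p\in\Q$.
\end{thm}

\noindent The last term is the new one. It is present exactly when $g>1$, and it turns a homological complication into an obstruction. To use it we must control the Dedekind sums. For this we adapt the signature argument of Boyer and Lines, which Ni and Wu combined with sums of correction terms for knots in $S^3$, \cite{NW1}. Torsion in $H_1(M)$ introduces an error term in that argument, and we remove it by arithmetic.

\medskip\noindent{\bf Summary by section:}

\medskip\noindent Section \ref{sec:fill} describes the surgery cobordisms and collects the facts we need about Dedekind sums. In section \ref{sec:corr} we prove Theorem \ref{thm:mono}. Section \ref{sec:sig} bounds the difference between the Dedekind sums of a purely cosmetic pair, and section \ref{sec:link} shows that the difference is zero. In section \ref{sec:alex} we bring in the Alexander polynomial and prove Theorems \ref{thm:general} and \ref{thm:Lspace} and Corollary \ref{cor:compl}. Section \ref{sec:cross} treats crossing changes.

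\medskip\noindent{\bf Note:} Floer homology has $\Z/2$ coefficients. An L-space is a rational homology sphere with $\dim\widehat{HF}(Y)=|H_1(Y;\Z)|$. We do not prove either conjecture in full. For $b_1(M)=1$, what remains is the case of null-homologous knots with $\Delta''(1)=0$ and at most one L-space surgery, which includes the open cases in $S^3$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Dehn Fillings and Surgery Cobordisms}\label{sec:fill}

\subsection{Background and Notation}

From now on $b_1(M)=1$. Let $H=H_1(M;\Z)$, with torsion subgroup $T$. Complete $\la$ to a basis $\mu,\la$ of $H_1(\partial M;\Z)$, oriented like the meridian and longitude of a knot in $S^3$. The group $H_2(M,\partial M;\Z)\cong\Z$ has a generator $F$ with boundary $g\la$. Intersection with $\pm F$ is a surjection $f:H\to\Z$ with kernel $T$ and $f(\mu)=g$.

We write each slope other than $\la$ as $\ga=p\mu+q\la$ with $p>0$. Then $H_1(M(\ga))=H/\langle\ga\rangle$ has order $pg|T|$. The image of $H_1(\partial M)$ in this group is generated by the class $\kappa$ of the core, and $\la=\pm p\kappa$. Since the kernel of $H_1(\partial M)\to H$ is generated by $g\la$, the order of $\kappa$ is $pg$. Its self-linking number is $\pm q^*/p$, where $qq^*\equiv1\bmod p$, and so has order $p$.

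Let $V$ be the solid torus with the same boundary as $M$ in which $\la$ bounds a disc. We write $L(\ga)=V(\ga)$. This lens space is $p/q$ surgery on the unknot.

Since $b_1(M(\la))=1$, and since the order of the homology determines $p$, any purely cosmetic pair can be written
\begin{equation}\label{eq:pair}
\al=p\mu+q\la,\qquad \be=p\mu+q'\la,\qquad u:=q-q'>0 .
\end{equation}
To such a pair we attach the number
$$
m=12p\,\big(s(q,p)-s(q',p)\big).
$$

\subsection{Adjacent Slopes}

Call $\ga=p\mu+q\la$ and $\ga'=p'\mu+q'\la$ {\em adjacent}, in this order, if $p,p'>0$ and $qp'-q'p=1$. Then $q/p-q'/p'=1/pp'$. The Farey sequences show that any two rational numbers are joined by a decreasing chain of adjacent ones.

For adjacent slopes, the two filling solid tori and $\partial M\times[0,1]$ together form a three-sphere. Gluing $B^4$ to $M\times[0,1]$ along $\partial M\times[0,1]$ therefore gives a cobordism $W$ from $M(\ga)$ to $M(\ga')$. It is the trace of the surgery on the core.

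\begin{lemma}\label{lem:W}
We have $b_1(W)=0$, and $H_2(W;\Z)\cong\Z$ has a generator $\widehat F$ of square $-g^2pp'$. There is an identification $H^2(W;\Z)=H$ under which evaluation on $\widehat F$ is $f$, and the restrictions to the ends are the quotient maps to $H/\langle\ga\rangle$ and $H/\langle\ga'\rangle$.
\end{lemma}

\pf{Proof} Collapsing $B^4$ gives a homotopy equivalence $W\simeq M/\partial M$. Thus $H_1(W)=H_1(M,\partial M)$ is finite, $H_2(W)=H_2(M,\partial M)$, and $H^2(W)=H^2(M,\partial M)=H$. The statements about evaluation and restriction follow from the naturality of Poincar\'e duality.

The class $\widehat F$ is $\pm F$ capped off in $B^4$. Its square is $g^2$ times the linking number of two parallel copies of $\la$ on the Heegaard torus of $S^3$. As $\la=p'\ga-p\ga'$, this linking number is $\pm pp'$, with the same sign for all adjacent pairs. The pair $\mu$, $\mu-\la$, which gives $-1$ surgery, shows that the sign is negative. \done

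\subsection{Dedekind Sums}

We use the following facts, all in \cite{RG}.
\begin{enumerate}
\item[(D1)] $s(q,p)$ depends only on $q \bmod p$, and $s(q^*,p)=s(q,p)=-s(-q,p)$.
\item[(D2)] For coprime $p,p'>0$ we have $s(p',p)+s(p,p')=-\frac14+\frac{p^2+p'^2+1}{12pp'}$.
\item[(D3)] $12p\,s(q,p)$ is an even integer, congruent to $q+q^*$ modulo $p$. It is divisible by $3$ if $p$ is not.
\item[(D4)] For $B=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ put $c_B=c$, and let
$$\Phi(B)=\frac{a+d}c-12\sign(c)\,s(d,|c|)$$
if $c\ne0$, and $\Phi(B)=b/d$ if $c=0$. Then
$$\Phi(PB)=\Phi(P)+\Phi(B)-3\sign(c_Pc_Bc_{PB}),$$
and $\Phi(B)-3\sign(c(a+d))$ is invariant under conjugation.
\end{enumerate}

\section{Correction Terms and Indices}\label{sec:corr}

We recall the inequality of Ozsv\'ath and Szab\'o, \cite[Theorem 9.6]{OS1}. If $W$ is a negative definite cobordism from $Y$ to $Y'$, both rational homology spheres, and $b_1(W)=0$, then every $\mathfrak t\in Spin^c(W)$ satisfies
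\begin{equation}\label{eq:OS}
d(Y',\mathfrak t|_{Y'})-d(Y,\mathfrak t|_Y)\ \ge\ \frac{c_1(\mathfrak t)^2+b_2(W)}4 .
\end{equation}

\subsection{The Index of a $Spin^c$ Structure}

Let $W$ be the cobordism between adjacent slopes $\ga,\ga'$. Define
$$
A(\mathfrak t)=\frac1{2g}\,\langle c_1(\mathfrak t),\widehat F\rangle .
$$
By Lemma \ref{lem:W}, $Spin^c(W)$ is an $H$-torsor and $A(\mathfrak t+h)=A(\mathfrak t)+f(h)/g$. Hence the values of $A$ fill a coset $\mathcal A$ of $\frac1g\Z$, and each level set is a single $T$-orbit.

Restriction identifies $Spin^c(M(\ga))$ with $Spin^c(W)/\langle\ga\rangle$, and adding $\ga$ raises $A$ by $p$. So the index descends to a map
$$Spin^c(M(\ga))\longrightarrow\mathcal A/p\Z,$$
and each level set of $A$ restricts bijectively onto a fiber of this map. The same holds at the other end with $p'$ in place of $p$. In terms of the index, (\ref{eq:OS}) reads
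\begin{equation}\label{eq:index}
d(M(\ga'),\mathfrak t)-d(M(\ga),\mathfrak t)\ \ge\ \frac14-\frac{A(\mathfrak t)^2}{pp'} .
\end{equation}

\subsection{Averaging over the Lifts}

\pf{Proof of Theorem \ref{thm:mono}} It suffices to compare adjacent slopes. Choose independently and uniformly
$$
x\in\Big\{-\frac{p-1}2,\ldots,\frac{p-1}2\Big\},\qquad
x'\in\Big\{-\frac{p'-1}2,\ldots,\frac{p'-1}2\Big\},
$$
where both progressions have step $1$, and
$$
y\in\Big(\mathcal A-\frac{p+p'}2\Big)\cap\Big[-\frac12,\frac12\Big).
$$
Then $x+x'+y\in\mathcal A$. Choose $\mathfrak t$ uniformly among the $|T|$ structures with $A(\mathfrak t)=x+x'+y$.

The sum $x+y$ is uniform on $pg$ consecutive points of a progression of step $1/g$. So for each value of $x'$ the index is uniform in $\mathcal A/p\Z$, and the restriction of $\mathfrak t$ is uniform in $Spin^c(M(\ga))$. By symmetry it is also uniform in $Spin^c(M(\ga'))$. The expectation of the left side of (\ref{eq:index}) is therefore $\dd(M(\ga'))-\dd(M(\ga))$.

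The variables $x$ and $x'$ have mean zero and variances $(p^2-1)/12$ and $(p'^2-1)/12$. The variable $y$ has variance $(1-g^{-2})/12$, and its mean is at most $1/2g$ in absolute value. Thus
$$
\mathbb E\,A(\mathfrak t)^2\ \le\ \frac{p^2+p'^2-2}{12}+\frac{1-g^{-2}}{12}+\frac1{4g^2}
=\frac{p^2+p'^2+1}{12}-\frac{1-g^{-2}}6 .
$$
Since $qp'-q'p=1$, (D1) gives $s(q,p)=s(p',p)$ and $s(q',p')=-s(p,p')$. Taking expectations in (\ref{eq:index}) and applying (D2), we find
$$
\dd(M(\ga'))-\dd(M(\ga))\ \ge\ s(q',p')-s(q,p)+\frac{1-g^{-2}}6\Big(\frac qp-\frac{q'}{p'}\Big).
$$
This is the claim. \done

\noindent{\bf Example:} For the twisted $I$-bundle over the Klein bottle, $g=2$. With a suitable $\mu$, the slopes $\mu+\la$, $\mu$, $\mu-\la$ give the two orientations of $L(4,1)$ with $\mathbb{RP}^3\#\mathbb{RP}^3$ between them. The means $\dd$ are $-\frac18$, $0$, $\frac18$, so the constant in Theorem \ref{thm:mono} is attained.

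\medskip
The two fillings in a purely cosmetic pair have the same $\dd$. Hence:

\begin{lemma}\label{lem:lower}
A purely cosmetic pair satisfies $m\ge 2u\,(1-g^{-2})$.
\end{lemma}

\noindent When $p=1$ we have $m=0$, and this already gives $g=1$. The next two sections prove that $m=0$ for every $p$.

\section{Signature Invariants}\label{sec:sig}

For a closed oriented three-manifold $Y$ and a character $\chi:H_1(Y)\to S^1$, let $\rho(Y,\chi)$ be the invariant of Atiyah, Patodi and Singer, \cite{APS}. If $\chi$ is defined on a compact oriented four-manifold $X$, the sum of $\rho$ over the components of $\partial X$ is $\sigma(X)-\sigma_\chi(X)$, where $\sigma_\chi$ is the twisted signature. For lens spaces,
\begin{equation}\label{eq:lens}
\sum_\chi\rho\big(L(p\mu+q\la),\chi\big)=\pm4p\,s(q,p),
\end{equation}
with a sign that does not depend on $p$ or $q$. Fix a purely cosmetic pair as in (\ref{eq:pair}).

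\subsection{A Common Group of Characters}

The two fillings need not have the same characters. We look for a set of characters which they share and which every homeomorphism must preserve. Put
$$
X_N(\ga)=\{\chi:H\to S^1\ \mid\ \chi(\ga)=1,\ \chi^N=1\}.
$$

\begin{lemma}\label{lem:char}
There is an $N\geq 1$ for which $X_N(\al)=X_N(\be)$, every $\chi$ in this group has $\chi(\la)=1$, and $\chi\mapsto\chi(\mu)$ maps the group onto the $p$-th roots of unity.
\end{lemma}

\pf{Proof} Let $G=H/\langle\al\rangle$. We first find $N$ such that the core $\kappa$ has order exactly $p$ in $G/NG$. For each prime $\ell$ dividing $p$, let $\kappa_\ell$ be the component of $\kappa$ in the $\ell$-primary part $G_\ell$.

If $p\kappa_\ell=0$, choose $j_\ell$ with $\ell^{j_\ell}G_\ell=0$. Since $p$ divides the order of $\kappa$, we have $(p/\ell)\kappa_\ell\neq0$. If $p\kappa_\ell\ne0$, let $j_\ell$ be the largest integer with $p\kappa_\ell\in\ell^{j_\ell}G_\ell$. Maximality implies $(p/\ell)\kappa_\ell\notin\ell^{j_\ell}G_\ell$. In both cases the order of $\kappa_\ell$ modulo $\ell^{j_\ell}G_\ell$ is the $\ell$-part of $p$. So $N=\prod_{\ell\mid p}\ell^{j_\ell}$ has the required property.

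The image of $H_1(\partial M)$ in $G/NG$ is now cyclic of order $p$. The class $\la=\pm p\kappa$ vanishes there, so $\mu$ generates it. As $X_N(\al)$ is the dual of $G/NG$, this proves the last two assertions for $X_N(\al)$. It follows that its elements kill $\be$, so $X_N(\al)\subset X_N(\be)$. The two groups have the same order because $H_1(M(\al))\cong H_1(M(\be))$. \done

\subsection{Comparison with Lens Spaces}

Call the group in Lemma \ref{lem:char} $Z$. Each $\chi\in Z$ agrees on $\partial M$ with a unique character $\chi_0$ of $V$. Set
$$
e(\chi)=\big[\rho(M(\be),\chi)-\rho(M(\al),\chi)\big]-\big[\rho(L(\be),\chi_0)-\rho(L(\al),\chi_0)\big].
$$

\begin{lemma}\label{lem:defect}
We have $|e(\chi)|\le2$. If $\chi(\mu)\ne1$, or if $\chi$ is trivial, then $e(\chi)=0$.
\end{lemma}

\pf{Proof} Let $V_\al$ and $V_\be$ be the filling solid tori. Form a four-manifold $U$ by attaching $M\times I$, $V_\al\times I$ and $V_\be\times I$ to the product of $\partial M$ with a triangle, one along each side. Its boundary consists of $-M(\al)$, $M(\be)$ and the lens space $V_\al\cup V_\be$. Form $U_0$ in the same way with $V$ in place of $M$. The characters $\chi$ and $\chi_0$ extend over $U$ and $U_0$, and agree on $V_\al\cup V_\be$.

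By Wall's theorem, \cite{Wall1}, $\sigma(U)$ depends only on the three lines spanned by $\la,\al,\be$ in $H_1(\partial M;\Q)$. So $\sigma(U)=\sigma(U_0)$, and
$$
e(\chi)=\sigma_{\chi_0}(U_0)-\sigma_\chi(U).
$$
In particular $e(\chi)=0$ for trivial $\chi$.

Now use coefficients twisted by $\chi$. Let $K_1,K_2,K_3$ be the kernels of the maps from $H_1(\partial M)$ to the homology of $M$, $V_\al$, $V_\be$. The Mayer--Vietoris sequence maps $H_2(U)$ to
$$
E=\{(x_1,x_2,x_3)\in K_1\oplus K_2\oplus K_3\ \mid\ x_1+x_2+x_3=0\}.
$$
The kernel of this map is generated by classes from the three pieces. These can be pushed into $\partial U$, so they lie in the radical of the intersection form. Hence $|\sigma_\chi(U)|\le\dim E$.

If $\chi(\mu)\ne1$, the twisted homology of the torus vanishes and $E=0$. Otherwise $\chi$ is trivial on $\partial M$. By duality each $K_i$ is then a line in $\C^2$, and $K_2\ne K_3$, so $\dim E=1$. The same bounds hold for $U_0$. \done

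\noindent{\bf Note:} The error $e(\chi)$ can be non-zero for a general pair of slopes. In the example of section \ref{sec:corr}, the character of order two has $|e(\chi)|=2$ for the slopes $\mu\pm\la$.

\begin{lemma}\label{lem:upper}
A purely cosmetic pair satisfies $|m|<6$.
\end{lemma}

\pf{Proof} For both fillings, $Z$ is the group of all characters of order dividing $N$. An orientation-preserving homeomorphism therefore permutes $Z$, and the first bracket in $e(\chi)$ sums to zero over $Z$. Each $p$-th root of unity occurs as $\chi(\mu)$ for exactly $z=|Z|/p$ characters. By (\ref{eq:lens}) and Lemma \ref{lem:defect},
$$
z\cdot4p\,|s(q,p)-s(q',p)|=\Big|\sum_{\chi\in Z}e(\chi)\Big|\le2(z-1).
$$
The left side is $z|m|/3$. \done

\section{Linking Forms and Dedekind Sums}\label{sec:link}

Lemmas \ref{lem:lower} and \ref{lem:upper}, together with (D3), leave only $m=0,2,4$. To exclude the last two values we use the linking form at the prime $3$.

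\begin{lemma}\label{lem:three}
Suppose a purely cosmetic pair has $3\mid p$. If $g=1$, or if the exponent of $3$ in $p$ is odd, then $q\equiv q'\bmod3$.
\end{lemma}

\pf{Proof} Write $p=3^ap_0$ with $3\nmid p_0$. The $3$-primary part of the linking form of $L(p\mu+q\la)$ is cyclic of order $3^a$, and a generator has self-linking $\pm qp_0/3^a$, with a fixed sign.

Suppose $g=1$. Then $M(\ga)$ is surgery on a null-homologous knot in $M(\mu)$, and its linking form is the orthogonal sum of those of $M(\mu)$ and $L(\ga)$. A linking form on a $3$-group splits into forms on free $\Z/3^i$-modules. The determinant of each summand modulo $3$ is an invariant of the form, \cite{Wall2}, and is multiplicative under orthogonal sum. Comparing these invariants for $i=a$ gives $q\equiv q'\bmod 3$.

For general $g$, let $w(Y)$ be the class of the linking form of $Y$ in the Witt group $W(\Q/\Z)$. For a cobordism between rational homology spheres, the difference between the classes of the ends is determined by the rational intersection form, \cite{AHV}. By Lemma \ref{lem:W}, the cobordism between adjacent slopes has rational form $\langle-pp'\rangle$, both for $M$ and for $V$. So $w(M(\ga))-w(L(\ga))$ does not depend on $\ga$, and hence $w(L(\al))=w(L(\be))$. When $a$ is odd, the components of these classes in $W(\mathbb F_3)$ are $\langle\pm qp_0\rangle$ and $\langle\pm q'p_0\rangle$. The classes $\langle1\rangle$ and $\langle-1\rangle$ are distinct in $W(\mathbb F_3)$, so again $q\equiv q'\bmod 3$. \done

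\begin{lemma}\label{lem:zero}
A purely cosmetic pair has $m=0$ and $g=1$.
\end{lemma}

\pf{Proof} By Lemma \ref{lem:lower} it is enough to show that $m=0$. Assume that $m=2$ or $4$. By (D3), $3\mid p$ and
\begin{equation}\label{eq:cong}
qq'\,m\equiv u\,(qq'-1)\bmod p .
\end{equation}
Reduce modulo $3$. The left side is non-zero, so
\begin{equation}\label{eq:mod3}
qq'\equiv-1,\qquad q\not\equiv q',\qquad m\equiv2u \pmod 3 .
\end{equation}
Lemma \ref{lem:three} now shows that $g\ge2$, and Lemma \ref{lem:lower} gives $m\ge\frac32u$. With (\ref{eq:mod3}) this leaves $(m,u)=(2,1)$ or $(4,2)$. In both cases $m=2u$, and (\ref{eq:cong}) becomes
\begin{equation}\label{eq:div}
u\,(qq'+1)\equiv0\bmod p .
\end{equation}

\noindent{\bf Case I:} $(m,u)=(2,1)$. Here $q'\equiv-q^*\bmod p$, so $s(q',p)=-s(q,p)$ by (D1). Then $m=24p\,s(q,p)$ is divisible by $4$, by (D3). This is a contradiction.

\medskip\noindent{\bf Case II:} $(m,u)=(4,2)$. Write $q=r+1$ and $q'=r-1$. By (\ref{eq:div}), $p$ divides $2r^2$, so
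$$
P=\begin{pmatrix}1-2r&2r^2/p\\-2p&1+2r\end{pmatrix}
$$
lies in $SL_2(\Z)$. It is parabolic and fixes the column vector $(r,p)$. Let $(k,n)$ be the primitive vector in that direction. Then $P$ is conjugate to $\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ for an integer $c$, and the lower left entry shows that $cn^2=2p$. Conjugation invariance in (D4) gives $\Phi(P)=c-3$.

Choose $B=\left(\begin{smallmatrix}q&b\\p&d\end{smallmatrix}\right)\in SL_2(\Z)$. Then $PB=\left(\begin{smallmatrix}-q'&*\\-p&2-d\end{smallmatrix}\right)$, and by (D1)
$$
\Phi(B)=\frac{q+d}p-12s(q,p),\qquad \Phi(PB)=\frac{q'+d-2}p-12s(q',p).
$$
The product formula in (D4) says that $\Phi(PB)=\Phi(P)+\Phi(B)-3$. Substituting, we get
$$
m=p\,(c-6)+4 .
$$
Thus $c=6$ and $p=3n^2$. The exponent of $3$ in $p$ is odd, so Lemma \ref{lem:three} contradicts (\ref{eq:mod3}). \done

\section{Alexander Invariants and L-Spaces}\label{sec:alex}

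When $g=1$, the core of $M(\mu)$ is null-homologous. We normalize its Alexander polynomial $\Delta=\Delta_M$ so that $\Delta(t)=\Delta(t^{-1})$ and $\Delta(1)=|T|$.

\subsection{The Casson--Walker Invariant}

\pf{Proof of Theorem \ref{thm:general}} By Lemma \ref{lem:zero}, $g=1$ and $s(q,p)=s(q',p)$. For a null-homologous knot, the surgery formula for the Casson--Walker invariant, \cite{BL}, \cite{Wal}, reads in Casson's normalization
$$
\la_{CW}\big(M(p\mu+q\la)\big)=\la_{CW}(M(\mu))-\frac12s(q,p)+\frac q{2p}\,\frac{\Delta''(1)}{\Delta(1)} .
$$
The left side is the same for $q$ and $q'$. Hence $\Delta''(1)=0$. \done

\subsection{Euler Characteristics}

We quote three results on the knot Floer homology of the core $K_\ga\subset M(\ga)$, which need not be null-homologous. We state them for irreducible $M$ with $g=1$ and $\ga=p\mu+q\la$. The map $f$ gives $\widehat{HFK}(K_\ga)$ a relative $\Z$-grading.
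\begin{enumerate}
\item[(F1)] If $M$ has two L-space fillings, there is a slope $\ga\neq\la$ with $\dim\widehat{HFK}(K_\ga)=|H_1(M(\ga))|$, \cite[Proposition 1.3]{RR}. See also \cite{HRW}.
\item[(F2)] The graded Euler characteristic of $\widehat{HFK}(K_\ga)$ is the torsion $(1-t^p)\Delta(t)/(1-t)$, up to $\pm t^i$, \cite[\S2]{RR}.
\item[(F3)] If $\partial M$ is incompressible, the highest and lowest gradings in which $\widehat{HFK}(K_\ga)$ is non-zero differ by $p$ plus the Thurston norm of $F$, \cite{Ni}, \cite[Theorem 2.2]{NW2}.
\end{enumerate}

\pf{Proof of Theorem \ref{thm:Lspace}} Write $M=M_0\#Y_0$ with $M_0$ irreducible and $Y_0$ closed. A summand of an L-space is an L-space, and $Y_0$ can be cancelled from an oriented homeomorphism type by the uniqueness of prime decompositions. So we may assume that $M$ is irreducible. It has $b_1=1$ because it has an L-space filling.

Suppose there is a purely cosmetic pair. By Theorem \ref{thm:general}, $g=1$ and $\Delta''(1)=0$. Take a slope $\ga=p\mu+q\la$ as in (F1), unrelated to the pair, and put
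$$Q(t)=(1+t+\cdots+t^{p-1})\Delta(t).$$
Then $Q(1)=p|T|$ is the total dimension of $\widehat{HFK}(K_\ga)$. So there is no cancellation in (F2), and the coefficients of $Q$ are the dimensions of the graded pieces. In particular they are non-negative.

Write $\Delta(t)=|T|+(t-2+t^{-1})R(t)$, where $R$ is a symmetric Laurent polynomial. Then $2R(1)=\Delta''(1)=0$. Expanding in increasing powers of $t$,
$$
R(t)+|T|\,(t+2t^2+3t^3+\cdots)=\frac{t\,\Delta(t)}{(1-t)^2}=\frac{t\,Q(t)}{(1-t)(1-t^p)} .
$$
The right side has non-negative coefficients. So the coefficients of $R$ in degrees $\le0$ are non-negative, and by symmetry all of them are. As $R(1)=0$, we conclude that $R=0$. The extreme gradings of $\widehat{HFK}(K_\ga)$ then differ by $p-1$, which contradicts (F3). \done

\pf{Proof of Corollary \ref{cor:compl}} Let $M$ be the exterior of $K$ and $\al$ its meridian. An orientation-preserving homeomorphism from the exterior of $K'\subset Y$ to $M$ carries the meridian of $K'$ to a slope $\be$ with $M(\be)\cong Y\cong M(\al)$. In case (1), Theorem \ref{thm:Lspace} gives $\be=\al$. In case (2), the two orders are $pg$ and $p$, so $g>1$, and Theorem \ref{thm:general} gives $\be=\al$. The homeomorphism therefore extends over the solid tori and takes $K'$ to $K$. \done

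\section{Cosmetic Crossings}\label{sec:cross}

The passage from surgeries to crossing changes follows \cite{LM}. We give the details, which apply equally to generalized crossing changes.

\pf{Proof of Corollary \ref{cor:cross}} Thicken the crossing disc to a ball $B$ that meets $K$ in two trivial arcs and has $C$ as its equator. Let $M$ be the double cover of $S^3-\operatorname{int}B$ branched along $K$, with covering involution $\tau$. Then $\Sigma(K)=M(\al)$ for a slope $\al$, so $b_1(M)=1$.

The circle $C$ lifts to two parallel curves on $\partial M$, of a slope $\delta$ with $|\al\cdot\delta|=1$. The crossing change adds $2n$ half twists along $C$, and each lifts to a Dehn twist along $\delta$. So the new knot has branched double cover $M(\be)$, where $\be=\al\pm2n\delta$. By hypothesis, $\al$ and $\be$ are purely cosmetic.

We claim that $\delta=\la$. The filling $M(\delta)$ is the branched double cover of the oriented resolution, a two-component link, so $H_1(M(\delta);\Z/2)\ne0$. On the other hand $H_1(\Sigma(K))$ has odd order $|\al\cdot\la|\,g|T|$. Hence $\al\cdot\la$ is odd and $\delta\cdot\la$ is even. The equation $|\be\cdot\la|=|\al\cdot\la|$ forces either $\delta\cdot\la=0$ or $\al\cdot\la=\mp n\,\delta\cdot\la$. Parity excludes the second alternative, which proves the claim. By Theorem \ref{thm:general}, $\delta$ is null-homologous in $M$, and therefore in $\Sigma(K)$.

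Now suppose that $\Sigma(K)$ is an L-space. Then $M(\al)$ and $M(\be)$ are both L-spaces, and Theorem \ref{thm:Lspace} shows that $\partial M$ is compressible. The equivariant loop theorem, \cite{MY}, provides a compressing disc $D$ with $\tau(D)=D$ or $\tau(D)\cap D=\emptyset$. Its boundary has slope $\la=\delta$.

The involution acts by $-1$ on $H_1(\partial M)$ and preserves the orientation of $M$. So if $\tau(D)=D$, then $\tau$ reverses the orientation of $D$ and exchanges its two sides. After pushing $D$ to one side, we may assume that $\tau(D)\cap D=\emptyset$. Then $D$ projects to an embedded disc in $S^3-\operatorname{int}B$ that misses $K$. An essential curve on the four-punctured sphere $\partial B-K$ is determined up to isotopy by the slope of its lifts, so the boundary of this disc is isotopic to $C$. Thus the change is nugatory.

Finally, the branched double cover of an alternating or quasi-alternating knot is an L-space, \cite{OS2}. \done

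\end{document}
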